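\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,url}

\title{Arithmetic progressions of totients with a fixed common difference}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\renewcommand{\phi}{\varphi}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\newcommand{\E}{\mathbf E}

\begin{document}

\begin{abstract}
There is an absolute constant $D$ such that the range of Euler's function contains arbitrarily long arithmetic progressions with common difference $D$. Deshouillers, Eyyunni and Gun had obtained this, with $D=4$, assuming Dickson's conjecture. More generally, any finite family of pairwise non-proportional linear forms, multiplied by $D$, takes totient values simultaneously infinitely often. For Carmichael's function we prove the same with the optimal constant $D=2$. The proofs use a recent bilinear estimate of OpenAI and a theorem of Fouvry and Radziwi\l\l.
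\end{abstract}

\maketitle

\section{Introduction}

A \emph{totient} is a value of Euler's function $\phi$. The number of totients up to $x$ is $x/(\log x)^{1+o(1)}$, and Ford \cite{Ford} found its exact order. Much less is known about the patterns they form. Since $p-1$ is a totient for each prime $p$, the Green--Tao theorem \cite{GT} gives arbitrarily long progressions of totients, but with no fixed bound on the common difference. Ford and Konyagin \cite{FK} used the work on bounded gaps between primes to find infinitely many pairs of totients at distance at most $154$.

Deshouillers, Eyyunni and Gun \cite{DEG} showed that Dickson's prime $k$-tuples conjecture implies the existence of arbitrarily long progressions of totients with common difference $4$. They asked whether one can at least prove, without hypothesis, that the totients have positive upper Banach density. We remove Dickson's conjecture from their theorem, at the price of replacing $4$ by another constant.

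\begin{thm}\label{thm:phi}
There is an absolute positive integer $D$ with the following property. Let $\Phi_j(n)=a_jn+b_j$, $1\le j\le k$, be pairwise non-proportional linear forms with integer coefficients and $a_j>0$. Then for infinitely many $n$, all of $D\Phi_1(n),\dots,D\Phi_k(n)$ are totients.
\end{thm}

\begin{cor}\label{cor}
The totients contain arbitrarily long arithmetic progressions with common difference $D$. Moreover, there is an infinite set of positive integers all of whose nonempty finite subsets sum to totients.
\end{cor}

The first assertion is the case $\Phi_j(n)=n+j$. For the second, having chosen $Dn_1,\dots,Dn_m$, take $n_{m+1}>n_m$ with $D(n_{m+1}+h)$ a totient for all $0\le h\le n_1+\dots+n_m$.

The point is that $D$ does not depend on $k$. Positive upper Banach density follows from the corollary, but it implies neither assertion; through Szemer\'edi's theorem it gives only differences that depend on the length. Our argument does not reach $D=4$, and it gives no numerical value for $D$.

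For Carmichael's function $\lambda(m)$, the exponent of $(\mathbf Z/m\mathbf Z)^\times$, we obtain the best possible constant. Its range has density zero (see \cite{FLP}), and all of its values other than $1$ are even.

\begin{thm}\label{thm:lambda}
For forms $\Phi_j$ as in Theorem \ref{thm:phi}, there are infinitely many $n$ for which all of $2\Phi_1(n),\dots,2\Phi_k(n)$ are values of $\lambda$. In particular, the range of $\lambda$ contains arbitrarily long runs of consecutive even numbers.
\end{thm}

Here is the plan. For almost every $t$ there are many small multipliers $d$ with $2td+1$ prime. We construct an integer $Q$ such that, for a large family of $d$ at once, $Q/d$ is a product of boundedly many shifted primes, up to bounded factors. Then $DQt$ is a totient for almost every $t$ free of certain small primes. We force $\Phi_j(n)$ to be divisible by its own $Q_j$ and discard the $k$ exceptional sets one at a time, so that no lower bound for prime $k$-tuples is needed. Most of the work lies in making the $Q_j$ pairwise coprime while keeping $D$ absolute.

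The deepest input is Proposition \ref{prop:II}, which we quote from a recent preprint of OpenAI \cite{OAI}. The construction of $Q$ uses Prachar's averaging over divisors \cite{Prachar} and Ruzsa's covering argument \cite{Ruzsa}. That the shifted primes generate a subgroup of finite index in the positive rationals, with representations of bounded length, goes back to Elliott \cite{Elliott} and Berrizbeitia--Elliott \cite{BE}; we prove the versions we need.

\subsection*{Notation}
The letters $p,q,\ell$ denote primes. An integer is \emph{$y$-rough} if it has no prime factor $p\le y$, and $V(y)=\prod_{p\le y}(1-1/p)$. We write $\omega(n)$ for the number of distinct prime factors of $n$ and $\tau(n)$ for the number of its divisors. With $x$ a large parameter, we put
\[ L=\log x,\qquad W=\exp(L^{0.24}),\qquad G=\exp(L^{0.8}). \]
We use the fundamental lemma of the sieve and the standard upper bound sieve for linear forms without further reference; see \cite{HR} and \cite[Chapter 6]{IK}.

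\section{Preliminaries}

\subsection{Two equidistribution estimates}
Fix an integer $K\ge10$ and exponents $0.1<\alpha_1<\dots<\alpha_K<0.105$. The $i$th \emph{band} $\cP_i$ is the set of primes in $[\exp(L^{\alpha_i}),\exp(2L^{\alpha_i})]$. An integer is \emph{band-free} if no band prime divides it. Let $\omega_i(h)$ count the primes of $\cP_i$ dividing $h$, and put
\[ V_i=\sum_{p\in\cP_i}\frac1p=\log2+o(1),\qquad
\cW(h)=\prod_{i=1}^K\frac{\omega_i(h)\,2^{1-\omega_i(h)}}{V_i}. \]
Note that $0\le\cW(h)\ll_K1$. The following is a special case of the one-sided marked Type II estimate of \cite[\S3]{OAI}; in the notation there, $v=0$ and $q=1/2$.

\begin{prop}\label{prop:II}
Fix $\delta,B>0$, and let $K$ be sufficiently large in terms of $\delta$ and $B$. Suppose that $|F(h)|\le1$ and $F(ph)=F(h)$ for all $h$ and all band primes $p$. Let $H_1,H_2\ge x^\delta$ with $H_1H_2=x$, let $I\subset[H_1,2H_1]$ be an interval, and let $|\beta_m|\le1$ be supported on the $W$-rough integers in $[H_2,2H_2]$. Then
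\[ \sum_{n\in I}\sum_m\Big(1_{n\ \mathrm{prime}}-\frac{1_{n\ W\text{-}\mathrm{rough}}}{V(W)\log n}\Big)\beta_m\,F(mn-1)\,\cW(mn-1)\ll xL^{-B}. \]
The implied constant depends only on $\delta,B,K$ and the $\alpha_i$.
\end{prop}

We also need a level of distribution slightly beyond $1/2$. The next statement is contained in a theorem of Fouvry and Radziwi\l\l\ \cite[Corollary 1.1]{FR}, since the primes in an interval satisfy the Siegel--Walfisz condition.

\begin{prop}\label{prop:FR}
Let $\exp(L^{0.05})\le N\le\exp(L^{0.2})$, let $I\subset[N,2N]$ be an interval, and let $|\beta_m|\le1$. For each fixed $B$,
\[ \sum_{r\le x^{0.503}}\bigg|\sum_{\substack{\ell\in I,\ m\\ x<\ell m\le2x}}\beta_m\Big(1_{\ell m\equiv-1\ (\mathrm{mod}\ r)}-\frac{1_{(\ell m,r)=1}}{\phi(r)}\Big)\bigg|\ll_B xL^{-B}. \]
\end{prop}

\subsection{Primes of the form $2td+1$}
Put
\[ Y=\exp(\tfrac32L^{\alpha_K}),\qquad T=x/Y. \]
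Let $\cD$ be the set of squarefree $d\in(Y/9,Y]$ that are composed of band primes and have a prime factor in every band. Each $d\in\cD$ has $K\le\omega(d)\le L^{0.01}$. Define
\[ \cA(t)=\{d\in\cD:\ 2td+1\text{ is prime}\}. \]
Results on small primes in a fixed class to almost all moduli also appear in \cite{TPC}. We need multipliers of this particular shape, so we give a direct deduction.

\begin{prop}\label{prop:almostall}
Fix $A>0$, and let $K$ be sufficiently large in terms of $A$. For large $x$, all but at most $T/L^A$ of the band-free $t\in(T,4T]$ satisfy
\begin{equation}\label{eq:many}
\#\cA(t)\ge Y/L^{1.11}.
\end{equation}
\end{prop}

\begin{proof}
Suppose that the set $\cB$ of exceptions has more than $T/L^A$ elements. Let $F(h)=1$ if deleting all band primes from $h$ leaves $2t$ with $t\in\cB$, and $F(h)=0$ otherwise. Put $a(n)=F(n-1)\cW(n-1)$ for $x<n\le2x$ and $a(n)=0$ elsewhere, and set
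\[ \cX=\sum_na(n)\prod_{p\mid n-1}\Big(1-\frac1p\Big)^{-1}\prod_{p\nmid n-1}\Big(1-\frac1{(p-1)^2}\Big). \]
Given $t\in\cB$, choose $\ell_i\in\cP_i$ freely for $i<K$, and then choose $\ell_K\in\cP_K$ with $x<2t\ell_1\cdots\ell_K+1\le2x$. The prime number theorem gives
\begin{equation}\label{eq:Xlower}
\cX\gg\#\cB\cdot Y/L^{\alpha_K}\gg x/L^{A+1}.
\end{equation}
If $a(p)\ne0$, then $p=2td+1$ with $t\in\cB$, where either $d\in\cA(t)$, or $d\le Y$ is divisible by the square of a band prime. Hence
\begin{equation}\label{eq:few}
\sum_pa(p)\log p\ll\#\cB\cdot Y/L^{0.11}=o(\cX).
\end{equation}
We shall contradict this.

Unless $h$ is divisible by the square of a prime in $\cP_1$, we have
\[ F(h)\cW(h)=\sum_{\substack{\ell m=h\\ \ell\in\cP_1}}\beta_m,\qquad
\beta_m=F(m)\frac{2^{-\omega_1(m)}}{V_1}\prod_{i\ge2}\frac{\omega_i(m)2^{1-\omega_i(m)}}{V_i}. \]
Both sides are bounded for all $h$. Proposition \ref{prop:FR} therefore gives, for every $B$,
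\[ \sum_{r\le x^{0.503}}\bigg|\sum_{r\mid n}a(n)-\frac1{\phi(r)}\sum_{(n-1,r)=1}a(n)\bigg|\ll xL^{-B}, \]
the excluded $h$ contributing $O(xL\exp(-L^{0.1}))$. Let $\delta$ be a small absolute constant, $z=x^\delta$, and $\epsilon=\exp(-0.001/\delta)$. Apply the fundamental lemma with level $x^{0.001}$, evaluating the main term separately for each $n$. For $y\in\{W,z\}$ and $z$-rough $m\le2\sqrt x$, we get
\begin{equation}\label{eq:sieve}
\sum_{\substack{m\mid n\\ n\ y\text{-rough}}}a(n)=(1+O(\epsilon))\frac{V(y)\cX}{\phi(m)}+E_m,\qquad\sum_m|E_m|\ll xL^{-B}.
\end{equation}
The constant in $O(\epsilon)$ is absolute. The cost $O(xL/(z\phi(m)))$ of dropping the condition $(n-1,m)=1$ is included in $E_m$.

Write $\log n$ as a sum over the prime power divisors of $n$. This gives
\[ \sum_pa(p)\log p=S_0-S_1-S_2+O(xL/z), \]
where, with $m$ and $n$ restricted to be $z$-rough,
\[ S_0=\sum_na(n)\log n,\quad S_1=\sum_{z<p\le\sqrt x}\sum_ma(pm)\log p,\quad S_2=\sum_{p>\sqrt x}\sum_{m>z}a(pm)\log p. \]
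Put $u=1/(2\delta)$. By \eqref{eq:sieve} with $y=z$ and Mertens' theorems,
\[ S_0-S_1=(\tfrac12+\delta+O(\epsilon))LV(z)\cX=((u+1)e^{-\gamma}+O(\epsilon u))\cX. \]

In $S_2$, divide the range of $m$ into $O(L/\eta)$ intervals $(N,(1+\eta)N]$, where $\eta=L^{-A-4}$. On each, replace the condition $x<pm\le2x$ by $x<pN\le2x$. The total error is $O(\eta xL^2)$. Proposition \ref{prop:II} with $B=2A+8$, and partial summation, let us replace the primes weighted by $\log p$ with the $W$-rough integers weighted by $1/V(W)$. We then restore the original condition. All these errors are $O(xL^{-A-2})=o(\cX)$. Dropping the requirement that the new variable exceed $\sqrt x$, and using \eqref{eq:sieve} with $y=W$, we find that
\[ S_2\le(1+O(\epsilon))\cX\sum_{\substack{z<m\le2\sqrt x\\ m\ z\text{-rough}}}\frac1{\phi(m)}+o(\cX). \]
If $b$ denotes Buchstab's function, the last sum tends to $\int_1^ub(v)\,dv=(u+1)b(u+1)-1$. Also $b(v)=e^{-\gamma}+O(e^{-v})$; see \cite[\S7.2]{MV}. Altogether,
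\[ \sum_pa(p)\log p\ge\big(1+O(u\epsilon+ue^{-u})\big)\cX\ge\tfrac12\cX \]
if $\delta$ is small enough. This contradicts \eqref{eq:few}.
\end{proof}

From now on $A\ge30$, and $K$ is as in Proposition \ref{prop:almostall}. We shall apply that proposition at many scales. For a large integer $t$, let $x_t$ be the value of $x$ for which $T$ is the power of $2$ with $T<2t\le2T$. Call $t$ \emph{regular} if, with all notation taken relative to $x_t$, the integer $2t$ is band-free and satisfies \eqref{eq:many}. This property of $t$ does not involve $x$.

As $d$ runs over $\cD$, the parameter $x_d$ takes $O(1)$ values, each with $L^{0.1}\le\log x_d\le L^{0.11}$. So $2d$ is band-free relative to $x_d$, and Proposition \ref{prop:almostall} shows that only $O(Y/L^3)$ elements of $\cD$ are not regular. Writing $\cA^*(t)$ for the set of regular elements of $\cA(t)$, we conclude that for large $x$, \eqref{eq:many} implies
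\begin{equation}\label{eq:manystar}
\#\cA^*(t)\ge Y/(2L^{1.11}).
\end{equation}

\subsection{Auxiliary estimates}
It follows from Page's theorem that, for an absolute $c>0$, there are arbitrarily large $R$ such that no Dirichlet $L$-function of conductor at most $R$ has a real zero exceeding $1-c/\log R$; compare Maier \cite{Maier}. Call $x$ \emph{good} if $\exp(L^{0.4})$ is such an $R$. For good $x$, the prime number theorem for progressions \cite[Chapter 20]{Dav} reads
\begin{equation}\label{eq:PNT}
\pi(y;r,1)=\frac{\mathrm{li}(y)}{\phi(r)}+O\big(y\exp(-c'L^{0.4})\big)\qquad(r\le\exp(L^{0.4}),\ y\ge G).
\end{equation}

\begin{lem}\label{lem:counts}
Let $x$ be large and good, let $G\le S\le x$, and let $v\le\exp(L^{0.395})$ be odd. Among the $W$-rough $g\in(S,2S]$, the number with $2vg+1$ prime is
\[ \gg\frac v{\phi(v)}\cdot\frac S{\log W\log S}. \]
If $u\ne u'$ are $W$-rough and at most $x$, the number with both $2vug+1$ and $2vu'g+1$ prime is
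\[ \ll\Big(\frac v{\phi(v)}\Big)^2\prod_{p\mid u-u'}\Big(1+\frac1p\Big)\cdot\frac S{\log W(\log S)^2}. \]
The implied constants are absolute.
\end{lem}

\begin{proof}
The second bound is the upper bound sieve. For the first, \eqref{eq:PNT} shows that $\asymp vS/(\phi(v)\log S)$ integers $g\in(S,2S]$ have $2vg+1$ prime, and that the multiples of $m$ have density $\phi(2v)/\phi(2vm)$ among them. This density is multiplicative, and equals $1/p$ or $1/(p-1)$ at $p$ according as $p\mid2v$ or not. Now use the fundamental lemma with level $\exp(L^{0.3})$. The remainders total $O(Sv\exp(L^{0.3}-c'L^{0.4}))$, which is negligible.
\end{proof}

The next lemma shows that a short list of band primes supplies a multiplier for almost every $t$.

\begin{lem}\label{lem:pool}
Fix $k$, and let $x$ be large. There are pairwise coprime integers $\Pi_1,\dots,\Pi_k$, each a product of at most $L^{0.26}$ distinct band primes, such that each of the sets
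\[ \cE_j=\{t\in(T,4T]\text{ band-free}:\ \text{no }d\in\cA^*(t)\text{ divides }\Pi_j\} \]
has at most $2T/L^A$ elements.
\end{lem}

\begin{proof}
Put $J=L^{0.25}$. Select each band prime $\ell$ independently with probability $J/\ell$, and let $\Pi$ be the product of those selected. For $t$ satisfying \eqref{eq:manystar}, let $Z_t=\sum J^{-\omega(d)}$, summed over the $d\in\cA^*(t)$ dividing $\Pi$. Then
\[ \E Z_t=\sum_{d\in\cA^*(t)}\frac1d\ge\frac1{2L^{1.11}},\qquad\mathrm{Var}\,Z_t\le\sum_{d,d'\in\cA(t)}c(d,d'), \]
where $c(d,d')=g/(dd'J^{\omega(g)})$ if $g=(d,d')>1$, and $c(d,d')=0$ otherwise. The squarefree products of band primes have bounded reciprocal sum. Hence, with sums over $\cD$,
\[ \sum_{d,d'}c(d,d')\ll\frac1J,\qquad\sum_dc(d,d)\ll J^{-K}\le L^{-2.5},\qquad\sum_{d'}c(d,d')\ll\frac{2^{\omega(d)}}d\le Y^{-1/2}. \]

Let $\Delta(t)$ be the sum of $c(d,d')$ over distinct $d,d'\in\cA(t)$, and fix an integer $m\ge50(A+1)$. By the upper bound sieve, $2m$ distinct elements of $\cD$ all lie in $\cA(t)$ for $\ll T(\log L/L)^{2m}$ values of $t\le4T$. In the expansion of $\Delta(t)^m$, the tuples with a repeated entry have total weight $O(Y^{-1/2})$. Thus
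\[ \sum_{t\le4T}\Delta(t)^m\ll TJ^{-m}(\log L/L)^{2m}. \]
Chebyshev's inequality gives $\mathbf{Pr}(Z_t=0)\ll L^{2.22}(\Delta(t)+L^{-2.5})$, and so
\[ \sum_t\mathbf{Pr}(Z_t=0)^m\ll TL^{-0.02m}\le TL^{-A-1}. \]
Let each $\Pi_j$ be the least common multiple of $m$ new independent copies of $\Pi$. By Markov's inequality and Proposition \ref{prop:almostall}, the bounds on $\#\cE_j$ and $\omega(\Pi_j)$ hold with probability $1-o(1)$. Two of the $\Pi_j$ share a prime with probability $O(J^2\sum_\ell\ell^{-2})=o(1)$.
\end{proof}

\section{Proof of Theorem \ref{thm:phi}}

\subsection{Products of two shifted primes}
Say that an integer \emph{splits} if it has at least $L^{0.3}$ ordered factorizations $hh'$ with $h,h'>G$ and with $2h+1$ and $2h'+1$ prime. A given prime occurs in at most two of these. So we can always choose one whose two primes are distinct and avoid any given set of bounded size.

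\begin{lem}\label{lem:dense}
There is an absolute $c_0>0$ with the following property. Let $x$ be large and good, let $M\le x$ be a positive integer, and let $\cS$ be a set of odd positive integers not exceeding $\exp(L^{0.39})$. Then there is a $W$-rough $e\le G^3$, coprime to $M$, such that $ev$ splits for at least $c_0\#\cS$ of the $v\in\cS$.
\end{lem}

\begin{proof}
Choose $20$ lists of $\lfloor L^{0.1}\rfloor$ primes, all independently and uniformly from $(W,2W]$. With probability $1-o(1)$ these primes are distinct and do not divide $M$. Let $U$ be their product, and let $\cU$ consist of the products of one prime from each list.

If $u,u'$ come from different selections, some random prime occurs in only one of them. Brun--Titchmarsh then gives $\mathbf{Pr}(m\mid u-u')\ll1/\phi(m)$ for $m\le\sqrt W$. This covers all squarefree $m$ composed of primes up to $L^{0.1}$. The prime factors exceeding $L^{0.1}$ of a positive integer below $x$ have bounded reciprocal sum. By Markov's inequality we can therefore fix the lists so that $(U,M)=1$, $U\le\exp(L^{0.35})$, $\#\cU\asymp L^2$, and
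\begin{equation}\label{eq:ss}
\sum_{\substack{u,u'\in\cU\\u\ne u'}}\ \prod_{p\mid u-u'}\Big(1+\frac1p\Big)^2\ll(\#\cU)^2.
\end{equation}

Now choose $g_1,g_2$ independently and uniformly from the $W$-rough integers in $(G,2G]$ that are coprime to $M$. There are $\asymp G/\log W$ of these, since the last condition removes only $O(GL/W)$. For $v\in\cS$, let $Z_v$ count the $u\in\cU$ for which both $2g_1vu+1$ and $2g_2U/u+1$ are prime. Put $\mu=v\,\#\cU/(\phi(v)(\log G)^2)$, so that $\mu\gg L^{0.4}$. Lemma \ref{lem:counts} and \eqref{eq:ss} give
\[ \E Z_v\gg\mu,\qquad\E Z_v^2-\E Z_v\ll\mu^2. \]
By the Paley--Zygmund inequality, $Z_v\ge L^{0.3}$ with probability at least an absolute $c_0>0$. In that event $ev$ splits, where $e=g_1g_2U$. Averaging over $v$ completes the proof.
\end{proof}

Set $m_0=\lfloor1/c_0\rfloor+1$. When $\#\cS=m_0$, the lemma gives two distinct $v,v'\in\cS$ with both $ev$ and $ev'$ splitting.

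\subsection{The group generated by rough shifted primes}
Given an integer $w$, a \emph{link} is a prime $q$ together with a factorization $q-1=2\sigma g$ in positive integers with $\sigma\le w$. We call $g$ its \emph{core}. A \emph{word} for a rational number $f$ is an identity $f=\prod g_i^{\pm1}$, possibly empty, in which the $g_i$ are the cores of links with distinct primes.

\begin{lem}\label{lem:base}
There is an absolute $w\ge3$ such that for all $y\ge3$ and all $Z$, every $y$-rough positive integer has a word whose cores are $y$-rough and whose primes satisfy $q>Z$ and $q\equiv3\pmod4$.
\end{lem}

\begin{proof}
Let $R_y$ be the multiplicative group generated by the primes exceeding $y$. Call a link \emph{of type $(w,y)$} if $\sigma\le w$ is odd and $g$ is $y$-rough. Let $\Gamma(w,y)$ be the set of $f\in R_y$ which, for every $Z$, have a word made of links of this type with primes exceeding $Z$. It is a group, because the primes of a second word can be taken larger than those of the first. Let $N(w,y)$ be its index in $R_y$. We must find $w$ with $N(w,y)=1$ for all $y$. We make three observations.

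First, $N(w,y)<m_0$. Given $m_0$ distinct elements of $R_y$, clear their denominators and apply Lemma \ref{lem:dense} with good $x\to\infty$. Some one pair $v,v'$ occurs for arbitrarily large $x$, and then $v/v'=ev/(ev')\in\Gamma(w,y)$.

Second, all but finitely many links of type $(w,y)$ have their core in $\Gamma(w,y)$. Indeed, suppose that the coset of $f$ contains infinitely many cores. Choose one, $g$, whose prime $q$ exceeds $Z$, and append a word for $f/g$ with primes exceeding $q$. This shows that $f\in\Gamma(w,y)$.

Third, let $y<\ell\le y'$. By Dirichlet's theorem there are infinitely many $y'$-rough $g$ with $2\ell g+1$ prime, since at most two classes are forbidden modulo each odd prime. By the second observation, all large such $g$ satisfy
\begin{equation}\label{eq:lg}
\ell g\in\Gamma(w,y),\qquad\text{and}\qquad g\in\Gamma(w',y')\ \text{ for }w'\ge\ell.
\end{equation}
The first relation shows that $R_{y'}$ maps onto $R_y/\Gamma(w,y)$. As $\Gamma(w,y')\subset\Gamma(w,y)$, the index $N(w,y)$ is nondecreasing in $y$.

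Choose $w\ge3$ to minimize $N(w)=\max_yN(w,y)$, and suppose that $N(w)>1$. Then some prime $\ell>y$ lies outside $\Gamma(w,y)$, for some $y$. Put $w'=\max(w,\ell)$, let $y'\ge\ell$, and take $g$ as in \eqref{eq:lg}. Then $g\notin\Gamma(w,y)$, so $g\in\Gamma(w',y')\setminus\Gamma(w,y')$. Hence $N(w',y')<N(w,y')\le N(w)$ for all $y'\ge\ell$. By monotonicity $N(w')<N(w)$, a contradiction.
\end{proof}

We fix this $w$ for the rest of the paper.

\subsection{Short words}
Lemma \ref{lem:base} bounds neither the length of a word nor the size of its primes. For regular integers we now bound both, while avoiding a prescribed sparse set of primes.

A \emph{cluster} with parameter $\xi\ge3$ is a set of at most $(\log\xi)^{10}$ primes in $[\xi,\exp((\log\xi)^{10})]$. For odd $m$, let $\kappa(m)$ be the least number of clusters that cover the prime factors of $m$. Then $\kappa(mm')\le\kappa(m)+\kappa(m')$, and $\kappa$ does not increase on passing to divisors. Every odd prime forms a cluster. Also $\kappa(m)\le1$ if $m\le x$ has no prime factor below $\exp(L^{0.1})$.

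\begin{lem}\label{lem:short}
Given $y_0\ge2w$ and a positive integer $\nu$, there is a $\nu'$ such that the following holds for all large good $x$. Let $M\le x$ be odd with $\kappa(M)\le\nu$, let $\cQ$ be a set of at most $\nu$ odd primes, and let $f\in\cD$ be regular and coprime to $M$. Then $f$ has a word with at most $8m_0$ links, in which every prime exceeds $y_0$ and lies outside $\cQ$, and every core $g$ is $y_0$-rough, is coprime to $M$, and has $g\le G^4$ and $\kappa(g)\le\nu'$.
\end{lem}

\begin{proof}
We begin with choices that do not depend on $x$, $M$ or $\cQ$. For $y\ge y_0$, take $Z(y)>y$ so large that for every regular $t\ge Z(y)$ the following hold relative to $x_t$: all band primes exceed $y$, we have $Y<t$, the bound \eqref{eq:manystar} holds for $2t$, and
\begin{equation}\label{eq:room}
\nu(\log Y)^{10}\,Y\exp(-L^{0.1})+\nu<Y/(2L^{1.11}).
\end{equation}
For each $y$-rough integer below $Z(y)$, fix a word from Lemma \ref{lem:base} with $y$-rough cores and with primes exceeding $y$. Let $H(y)>Z(y)$ exceed all the primes of these words.

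Put $y_{i+1}=\exp((\log H(y_i))^{10})$ for $i\ge0$. A cluster meets at most one of the intervals $(y_i,H(y_i)]$. So there is a $y\in\{y_0,\dots,y_{2\nu}\}$ for which $(y,H(y)]$ contains no prime factor of $M$ and no element of $\cQ$.

Next we descend from $t_0=f$, which is $y$-rough for large $x$. Suppose that $t_i\ge Z(y)$ is regular. Working relative to $x_{t_i}$, choose
\[ t_{i+1}\in\cA^*(2t_i)\quad\text{with}\quad(t_{i+1},M)=1,\quad4t_it_{i+1}+1\notin\cQ. \]
This is possible by \eqref{eq:room}, since $M$ has at most $\nu(\log Y)^{10}$ prime factors up to $Y$. Then $t_{i+1}<t_i$ is regular and $y$-rough, and $\kappa(t_{i+1})\le1$. We stop at the first $t_m<Z(y)$. The primes $4t_it_{i+1}+1$ are links with $\sigma=2$. They are strictly decreasing and are $1$ modulo $4$, so they differ from one another and from the primes in the word fixed for $t_m$.

Start with $t_0,t_1^{-1},t_2,\dots,t_m^{\pm1}$, and continue to $1$ by removing one factor of that word at a time. We obtain rationals $f=f_0,f_1,\dots,f_s=1$ in which each $f_{i-1}/f_i$ is a core or its reciprocal. These links have distinct primes and satisfy all the conditions of the lemma, but there may be too many of them. Returning to the original parameter $x$, note that each $f_i$ is a ratio of two $y_0$-rough integers up to $Y$, coprime to $M$, with $\kappa$ bounded independently of $x$.

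Form a graph on $\{0,\dots,s\}$. Join $i$ and $j$ if they are consecutive, if $f_i=f_j$, or if $f_i/f_j=n/n'$ for integers $n,n'\le G^4$ that split, are $y_0$-rough and coprime to $M$, and have $\kappa(n),\kappa(n')\le\nu'$. If $\nu'$ is large enough, any $m_0$ vertices span an edge. To see this when their values are distinct, multiply the values by the product of their denominators and apply Lemma \ref{lem:dense}, noting that $\kappa(e)\le1$.

Alternate vertices of a shortest path are pairwise nonadjacent. Hence some path from $0$ to $s$ has at most $2m_0$ edges. Each edge contributes at most four links. For edges of the third kind, we choose the factorizations in turn so as to avoid $\cQ$ and all the other primes on the path.
\end{proof}

\subsection{Construction of the moduli}

\begin{prop}\label{prop:Q}
There is an absolute integer $r$ with the following property. Given $y_0\ge2w$ and $\nu$, there is a $\nu''$ such that the following holds for all large good $x$. Let $M\le x$ be odd with $\kappa(M)\le\nu$, and let $\Pi$ be a product of at most $L^{0.26}$ distinct band primes, coprime to $M$. Then there is a $y_0$-rough integer $Q\le\exp(L^{0.81})$, with $(Q,M)=1$ and $\kappa(Q)\le\nu''$, such that for every regular $d\in\cD$ dividing $\Pi$, the quotient $Q/d$ is the product of the cores of at most $r$ links with distinct primes in $(y_0,G^5)$.
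\end{prop}

\begin{proof}
Put $E=\lfloor L^{0.015}\rfloor$, and let $\cB$ be the set of divisors of $\Pi^E\le\exp(L^{0.39})$. Apply Lemma \ref{lem:dense} to $\cB$, and then to the set of $\Pi^E/a$ as $a$ runs over the resulting subset. We obtain $e_1,e_2$ and a set $\cS\subset\cB$ with $\#\cS\ge c_0^2\#\cB$ such that
\[ e_1a\quad\text{and}\quad e_2\Pi^E/a\quad\text{split for every }a\in\cS. \]

If $d\in\cD$ divides $\Pi$, the proportion of $a\in\cB$ with $da\notin\cB$ is at most $\omega(d)/(E+1)=o(1)$. So $d\cS$ contains at least $\frac12c_0^2\#\cB$ elements of $\cB$. Let $\cF$ be a maximal set of regular $f\in\cD$ dividing $\Pi$ for which the sets $f\cS$ are pairwise disjoint. Then $\#\cF\le2/c_0^2$.

Put $r=4+8m_0\lfloor2/c_0^2\rfloor$. Apply Lemma \ref{lem:short}, with $\max(\nu,r)$ in place of $\nu$, to each $f\in\cF$ in turn, taking $\cQ$ to be the set of primes already used. This gives $f=n_f/m_f$, where $n_f$ and $m_f$ are products of cores and no prime is used twice. Define
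\[ Q=e_1e_2\Pi^E\prod_{f\in\cF}n_f. \]
It has the required size, roughness, coprimality and bound on $\kappa$.

Let $d\in\cD$ be a regular divisor of $\Pi$. By maximality, $da=fa'$ for some $f\in\cF$ and $a,a'\in\cS$. Therefore
\[ \frac Qd=(e_1a)\cdot\frac{e_2\Pi^E}{a'}\cdot m_f\prod_{f'\in\cF\setminus\{f\}}n_{f'}. \]
The first two factors split, so each is the product of the cores of two links whose primes have not yet been used.
\end{proof}

\subsection{Treating all the forms at once}
Fix the forms $\Phi_1,\dots,\Phi_k$. Let $y_0\ge2w$ exceed every $a_j$ and every $|a_ib_j-a_jb_i|$. Then no prime beyond $y_0$ divides two of the $\Phi_j(n)$. Take $A=4^k+4k+30$, choose $K$ accordingly, and let $\Pi_j$ and $\cE_j$ be as in Lemma \ref{lem:pool}. Implied constants may now depend on these data. The constants $w$ and $r$ do not.

\begin{lem}\label{lem:joint}
Let $x$ be large and good, and let $Q_1,\dots,Q_k\le\exp(L^{0.81})$ be $y_0$-rough and pairwise coprime. Then there is an $n>T$ such that $\Phi_j(n)=Q_js_jt_j$ for every $j$, where
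\begin{enumerate}
\item $s_j\in(G^5,T)$ is $W$-rough and coprime to $Q_j$, and $2s_j+1$ is prime;
\item $t_j\in(T,4T]$ is band-free and shares no prime factor exceeding $W$ with $Q_js_j$;
\item $t_j\notin\cE_j$.
\end{enumerate}
\end{lem}

\begin{proof}
Put $Z=\exp(L^{0.9})$, $S_j=a_jZ/Q_j$, $X=TZ$, and $R=Q_1\cdots Q_k$. Let $\Omega$ be the set of $n\in(\frac52X,3X]$ with $Q_j\mid\Phi_j(n)$ for all $j$. This is a progression modulo $R$. For $n\in\Omega$, the integer $m_j=\Phi_j(n)/Q_j$ lies in a fixed reduced class modulo $R/Q_j$.

We count the tuples $(n,s_1,\dots,s_k)$ with $n\in\Omega$ and $s_j\in(S_j,2S_j]$ that satisfy (1) and (2). The size conditions there are automatic. By Lemma \ref{lem:counts}, there are at least $S_j/L^2$ choices of a $W$-rough $s_j$ with $2s_j+1$ prime. Requiring the $s_j$ to be pairwise coprime and coprime to $R$ discards only $O(S_1\cdots S_kL/W)$ tuples.

Each remaining choice confines $n$ to one class modulo $Rs_1\cdots s_k=x^{o(1)}$, on which $t_j$ is a linear function. A prime beyond $y_0$ that divides its leading coefficient divides some $\Phi_i(n)$ with $i\ne j$, and so never divides $t_j$. Thus each prime beyond $y_0$ divides $t_j$ on at most one residue class. By the fundamental lemma, all the $t_j$ are band-free for a proportion $\gg\prod_{\ell}(1-k/\ell)\gg1$ of these $n$, the product being over band primes. The other condition in (2) removes a proportion $O(L/W)$. So there are $\gg X/(RL^{2k})$ tuples.

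A given $n$ occurs in at most $\prod_j\tau(m_j)$ tuples. By Shiu's theorem \cite{Shiu} on multiplicative functions in progressions,
\[ \sum_{n\in\Omega}\prod_j\tau(m_j)^2\le\sum_j\sum_{n\in\Omega}\tau(m_j)^{2k}\ll\frac XRL^{4^k}. \]
By Cauchy--Schwarz, $\gg X/(RL^{4^k+4k})$ distinct $n$ occur.

Finally, if $m_j=st$ with $t\in\cE_j$ and $s\le2S_j$, then $t$ determines $s$ modulo $R/Q_j$. The number of $n\in\Omega$ for which this happens is at most
\[ \#\cE_j\Big(\frac{2S_jQ_j}R+1\Big)\ll\frac X{RL^A}. \]
By the choice of $A$, some tuple also satisfies (3) for every $j$.
\end{proof}

\subsection{Completion of the proof}
Put $P=(2w)!$ and
\[ D=\phi(P^{r+3}). \]
Let $x$ be large and good. For $j=1,\dots,k$ in turn, obtain $Q_j$ from Proposition \ref{prop:Q} with
\[ \Pi=\Pi_j,\qquad M=Q_1\cdots Q_{j-1}\,\Pi_{j+1}\cdots\Pi_k. \]
By induction, $M$ is odd, at most $x$, and coprime to $\Pi_j$, and $\kappa(M)$ is bounded independently of $x$. The $Q_j$ are pairwise coprime, so Lemma \ref{lem:joint} supplies an $n>T$.

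Fix $j$. As $t_j\notin\cE_j$, there is a regular $d\in\cD$ dividing $\Pi_j$ with $2t_jd+1$ prime. Hence
\[ \Phi_j(n)=\frac{Q_j}d\cdot s_j\cdot(t_jd)=\prod_ig_i \]
is the product of the cores of at most $r+2$ links $q_i=2\sigma_ig_i+1$. The $q_i$ exceed $2w$. They are distinct, because those coming from $Q_j/d$ are below $G^5$, and $G^5<s_j<t_j$.

Each $2\sigma_i$ divides $P$. So $m=P^{r+3}/\prod_i(2\sigma_i)$ is an integer with the same prime factors as $P$, and $\phi(m)=D/\prod_i(2\sigma_i)$. Consequently
\[ \phi\Big(m\prod_iq_i\Big)=D\prod_ig_i=D\Phi_j(n). \]
There are arbitrarily large good $x$, and Theorem \ref{thm:phi} follows. \qed

\section{Carmichael's function}

Since $\lambda$ combines shifted primes by least common multiples, the multiplier $d$ need not be divided out of $Q_j$. We can therefore dispense with Proposition \ref{prop:Q}.

\begin{proof}[Proof of Theorem \ref{thm:lambda}]
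Keep the choices made before Lemma \ref{lem:joint}, and let $x$ be large and good. By Lemma \ref{lem:counts}, we can successively choose pairwise coprime $W$-rough integers $g_j\in(G,2G]$ with $2\Pi_jg_j+1$ prime. Apply Lemma \ref{lem:joint} with $Q_j=\Pi_jg_j$.

For each $j$, the integers $Q_j,s_j,t_j$ are pairwise coprime, and there is a $d\mid\Pi_j$ with $2t_jd+1$ prime. The primes $2Q_j+1<2s_j+1<2t_jd+1$ are distinct, and
\[ \lambda\big((2Q_j+1)(2s_j+1)(2t_jd+1)\big)=\mathrm{lcm}(2Q_j,\,2s_j,\,2t_jd)=2Q_js_jt_j=2\Phi_j(n). \]
Letting $x\to\infty$ through good values gives infinitely many $n$.
\end{proof}

\end{document}
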